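\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}

\keywords{Shannon orbit equivalence, entropy, amenable groups, skeletons}
\subjclass[2020]{Primary 37A20, Secondary 37A35}

\begin{document}
\title[Skeletons and Shannon orbit equivalence]{Skeletons, entropy and Shannon orbit equivalence of amenable group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given orbit equivalent free measure preserving actions of countably infinite amenable groups $G$ and $H$, we ask when they must have the same entropy. We prove that they do if their orbits carry a graph with infinite components whose edges have finite Shannon entropy, both as elements of $G$ and as elements of $H$. In particular, it is enough that one of the two cocycles be Shannon on one infinite finitely generated subgroup. Hence Shannon orbit equivalence preserves entropy unless $G$ and $H$ are both locally finite, which settles a problem left open by Kerr and Li. If both groups are locally finite, we show that any two free ergodic actions are Shannon orbit equivalent. The proofs use {\em skeletons} and {\em associated graphs}, resembling those of ordered Bratteli diagrams, for arbitrary graphs on orbits.
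\end{abstract}

\maketitle

\section{Introduction}

Orbit equivalence (Definition \ref{oe}) entered ergodic theory through the study of von Neumann algebras, and for amenable groups it is a very coarse relation. By the theorems of Dye \cite{Dye} and of Ornstein and Weiss \cite{OW}, all free ergodic probability measure preserving actions of countably infinite amenable groups are orbit equivalent, whatever their entropies. Entropy reappears once the orbit equivalence is suitably restricted. Instances of this range from Abramov's formula \cite{Ab} and Vershik's work on locally finite groups \cite{V95} to the theories of Kammeyer and Rudolph \cite{KR} and of Rudolph and Weiss \cite{RW}. The book \cite{KL16} contains the background that we need.

An orbit equivalence between an action $\alpha$ of $G$ and an action $\beta$ of $H$ can be pictured as two systems of coordinates on each orbit. A step from $x$ to $gx$ in the first system is a step by some element $\kappa(g,x)\in H$ in the second. Reading in the other direction gives elements $\lambda(t,x)\in G$. The cocycle $\kappa$ is called {\em Shannon} if each step can be translated with a finite amount of information, that is, if every function $\kappa(g,\cdot)$ has finite Shannon entropy. The orbit equivalence is {\em Shannon} if both cocycles are.

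Austin \cite{Au} proved that entropy is preserved when $G$ and $H$ are finitely generated and both cocycles are integrable. Kerr and Li proved that a Shannon orbit equivalence preserves entropy in two cases: when each of the groups is neither virtually cyclic nor locally finite \cite{KL21}, and when both are finitely generated and virtually Abelian \cite{KL24}. From a single Shannon cocycle their arguments give one inequality. In the introduction of \cite{KL24} they leave open whether entropy is preserved when neither group is locally finite and only one is assumed to be finitely generated and virtually Abelian. The basic undecided case is $G=\Z$. The difficulty is to bound the entropy of the products $\kappa(n,x)$ without any commutativity in $H$. At the other extreme, by a theorem of Vershik \cite{V95}, even bounded orbit equivalence fails to preserve entropy for actions of one locally finite group.

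In this article we answer the following questions. For which pairs $(G,H)$ of countably infinite amenable groups does Shannon orbit equivalence preserve entropy? Are both cocycles needed, and are they needed on the whole group? When entropy is not preserved, does any other invariant survive?

Our terminology comes from the work of Bezuglyi, Kwiatkowski and Yassawi \cite{BKY} on orderings of a Bratteli diagram. There an ordering stacks the towers of one level into those of the next. It is split into a {\em skeleton}, which records only the extremal edges for each tower, and a path in a connected {\em associated graph}. We make a similar separation for a finite piece of an orbit that is connected by a graph. We cut the piece into large towers, contract each tower to a vertex, and keep at most one edge per tower. These few edges already determine how the towers are placed relative to each other, so that the remaining edges never have to be multiplied out. Our notions are analogues of those in \cite{BKY}, and no theorem of that paper is used. Sparse trees are also the main tool of \cite{Au} and \cite{KL21}. Those trees are built inside F{\o}lner sets from the geometry of the group, which excludes virtually cyclic and locally finite groups. Ours are extracted from the given graph, and exist for every infinite amenable group.

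In Section \ref{prelim} we define the entropy of a graph on the orbits of an action. We call a graph a {\em link} if it has infinite components and its entropy is finite for both actions (Definition \ref{link}). In Section \ref{skeletons} we use skeletons twice. First we enlarge a link until its components are whole orbits (Proposition \ref{completion}), by an argument of the kind used in the theory of cost \cite{Ga}. Then we show that the shapes of large connected pieces of orbits carry no entropy (Proposition \ref{shapes}). Consequently entropy can be estimated along such pieces, however scattered they are in the group (Theorem \ref{patterns}).

Section \ref{preservation} contains the main results. An orbit equivalence of ergodic actions that has a link preserves entropy, and a stable one rescales it as in Abramov's formula (Theorem \ref{criterion}). It follows that $h(\alpha)=h(\beta)$ as soon as $\kappa$ is Shannon on one infinite finitely generated subgroup of $G$, with no assumption on $\lambda$ or on the amenable group $H$ (Theorem \ref{main}). This settles the problem of Kerr and Li and contains the three invariance theorems quoted above. It also applies to pairs of groups between which no Shannon orbit equivalence exists (Proposition \ref{growth} and Remark \ref{lamplighter}).

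In Section \ref{locfin}, which is independent of Theorem \ref{main}, we prove that any two free ergodic actions of any two infinite locally finite groups are Shannon orbit equivalent (Theorem \ref{trivial}). The proof orders the orbits of finite subgroups and ends with Vershik's lacunary isomorphism theorem. Together, the two theorems decide the first question above for all pairs of groups (Corollary \ref{dichotomy}).

Two questions remain. For an arbitrary pair of amenable groups, do free ergodic actions of equal entropy always admit an orbit equivalence with a link? Which groups of intermediate growth have an action that is Shannon orbit equivalent to an action of $\Z$?

\section{Orbit equivalence and entropy}\label{prelim}

\subsection{Main definitions on orbit equivalence}

{\em Throughout, $G$ and $H$ are countably infinite amenable groups, and $\alpha$ and $\beta$ are free measure preserving actions of $G$ and $H$ on standard probability spaces $(X,\mu)$ and $(Y,\nu)$.} All sets and maps are measurable, and null sets are ignored. We write $gx$ for $g\in G$ and $ty$ for $t\in H$, and we denote the orbit equivalence relations by $R_\alpha$ and $R_\beta$.

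An equivalence relation $E\subset R_\alpha$ on a set $A\subset X$ is {\em finite} if its classes $[x]_E$ are finite. It then has a {\em transversal} $B$, which meets each class once, and for every $f\geq 0$
\begin{equation}\label{transport}
\int_B\sum_{x\in[b]_E}f(x)\,d\mu(b)=\int_A f\,d\mu .
\end{equation}
In particular $\mu(B)=\int_A|[x]_E|^{-1}d\mu$. We shall often choose in each class one of finitely many objects, such as a point, a tree or an ordering. This can be done measurably, by fixing a Borel linear order on $X$ and taking the lexicographically least choice. By the theorem of Ornstein and Weiss \cite{OW}, $R_\alpha$ is an increasing union of finite equivalence relations.

\begin{definition}\label{oe}
A {\em stable orbit equivalence} between $\alpha$ and $\beta$ is a bijection between sets of positive measure in $X$ and in $Y$ that preserves the normalized measures and carries the restriction of $R_\alpha$ onto that of $R_\beta$. We use it to identify the two sets with one set $W$, and we write $R_W$ for the common relation on $W$.

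If $W=X=Y$, we have an {\em orbit equivalence}. Its {\em cocycles} $\kappa:G\times X\to H$ and $\lambda:H\times X\to G$ are defined by $gx=\kappa(g,x)x$ and $tx=\lambda(t,x)x$. It is {\em Shannon} if all the functions $\kappa(g,\cdot)$ and $\lambda(t,\cdot)$ have finite Shannon entropy.
\end{definition}

\subsection{Entropy}

A {\em labeling} is a map $P$ from $X$ to a countable set, and $\Ent_\mu(P)$ is the Shannon entropy of its law. For a finite set $F\subset G$ put $P^F(x)=(P(fx))_{f\in F}$. If $\Ent_\mu(P)<\infty$, then
\[
h(\alpha,P)=\inf_F\frac{\Ent_\mu(P^F)}{|F|},
\]
where $F$ runs over the finite sets containing the identity $e$. The entropy $h(\alpha)$ is the supremum of $h(\alpha,P)$ over labelings with finitely many values. We use the following standard facts; see \cite[Chapter 9]{KL16} and \cite{KL24}. The first two pass from finite labelings to labelings of finite entropy by approximation.

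\begin{enumerate}
\item[(E1)] If $\Ent_\mu(P)<\infty$, then $h(\alpha,P)\leq h(\alpha)$.
\item[(E2)] If a finite labeling $Q$ is measurable with respect to the $G$-translates of a labeling $P$, then $h(\alpha,Q)\leq\Ent_\mu(P)$.
\item[(E3)] The entropy of an action is the integral of the entropies of its ergodic components.
\end{enumerate}

Let $\eta(u)=u(1-\log u)$ for $0<u\leq 1$, and $\eta(0)=0$. This function is increasing, concave and subadditive, and $\eta(u)\geq u$. The indicator of a set $A$ has entropy at most $\eta(\mu(A))$. So if $\sum_i\eta(\mu(A_i))<\infty$, then the set $\{i:x\in A_i\}$ is finite for almost every $x$, and it defines a labeling whose entropy is at most this sum.

We also need two inequalities. The first is Gibbs' inequality. If a labeling $f$ equals a special symbol $*$ exactly outside a set $B$, and $q\geq0$ is a function with sum at most $1$ on the other symbols, then
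\begin{equation}\label{gibbs}
\Ent_\mu(f)\leq\eta(\mu(B))+\int_B-\log q(f(b))\,d\mu(b).
\end{equation}
The second is Finner's generalization of H\"older's inequality \cite{Fi}. Let $\Sigma$ be a finite set and $\mathcal A$ a countable set. Suppose that finitely many subsets $\Sigma_j\subset\Sigma$ have weights $u_j>0$ such that $\sum_{j:s\in\Sigma_j}u_j=1$ for every $s\in\Sigma$. If $p_j$ is a probability vector on $\mathcal A^{\Sigma_j}$ for each $j$, then
\begin{equation}\label{finner}
\sum_{w\in\mathcal A^\Sigma}\ \prod_j p_j(w|_{\Sigma_j})^{u_j}\leq1.
\end{equation}

\subsection{Graphs of finite entropy}

\begin{definition}
A {\em graph} is a symmetric subset $\Gamma$ of $R_\alpha$. For $g\in G$ put $\Gamma_g=\{x:(x,gx)\in\Gamma\}$. The {\em size} and the {\em entropy} of $\Gamma$ are
\[
\|\Gamma\|=\sum_{g\in G}\mu(\Gamma_g),\qquad I_\alpha(\Gamma)=\sum_{g\in G}\eta(\mu(\Gamma_g)).
\]
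The {\em star} of $\Gamma$ at $x$ is the set $S_\Gamma(x)=\{g:x\in\Gamma_g\}$.
\end{definition}

Thus $\|\Gamma\|$ is the average degree of $\Gamma$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item $I_\alpha$ is monotone and countably subadditive. If $I_\alpha(\Gamma)$ is finite, then $\|\Gamma\|$ and $\Ent_\mu(S_\Gamma)$ are at most $I_\alpha(\Gamma)$.
\item If $I_\alpha(\Gamma)<\infty$ and $\eps>0$, then there is $\delta>0$ such that $I_\alpha(\Phi)<\eps$ for every graph $\Phi\subset\Gamma$ with $\|\Phi\|<\delta$.
\item If $\Gamma_g=\emptyset$ for all $g$ outside a nonempty finite set $L$, then $I_\alpha(\Gamma)\leq|L|$. If moreover $\|\Gamma\|\leq u\leq1$, then $I_\alpha(\Gamma)\leq\eta(u)+u\log|L|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from the properties of $\eta$ listed above. In (2) we have $I_\alpha(\Phi)\leq\sum_g\eta(\min\{\delta,\mu(\Gamma_g)\})$, which tends to $0$ with $\delta$ by dominated convergence. In (3) the first bound holds because $\eta\leq 1$, and concavity gives $I_\alpha(\Gamma)\leq|L|\eta(u/|L|)$, which is the second.
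\end{proof}

Given a stable orbit equivalence, a graph contained in $R_W$ has a second entropy $I_\beta(\Gamma)$, defined in the same way from $H$ and $\nu$.

\begin{definition}\label{link}
A {\em link} for a stable orbit equivalence is a graph $\Gamma\subset R_W$ such that $I_\alpha(\Gamma)$ and $I_\beta(\Gamma)$ are finite, and the union of the infinite connected components of $\Gamma$ has positive measure. A link is {\em complete} if its components in $W$ are the classes of $R_W$.
\end{definition}

The next lemma will deal with the points outside $W$.

\begin{lemma}\label{retract}
Let $\alpha$ be ergodic and $\mu(W)>0$. There are a partition $(X_i)_{i\geq0}$ of $X$ and elements $g_i\in G$ such that $X_0=W$, $g_0=e$, $g_iX_i\subset W$ for all $i$, and $\sum_i\eta(\mu(X_i))<\infty$.
\end{lemma}

\begin{proof}
Let $A_i$ be the complement of $X_0\cup\dots\cup X_{i-1}$. By the mean ergodic theorem there is $g_i$ such that $X_i:=A_i\cap g_i^{-1}W$ has measure at least $\mu(A_i)\mu(W)/2$. Then $\mu(A_i)$, and with it $\mu(X_i)$, decays geometrically.
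\end{proof}

\section{Skeletons and associated graphs}\label{skeletons}

In this section we define skeletons and apply them in two situations. In Section \ref{completing} the towers are pieces of the components of a link. In Section \ref{connected} they are built from a fixed finite subset of $G$.

\subsection{Skeleton of a graph}

\begin{definition}
Let $D\subset E\subset R_\alpha$ be finite equivalence relations on a set $A$, and let $\Gamma$ be a graph. We call the classes of $D$ {\em towers}. The {\em graph associated to} an $E$-class $C$ is the finite multigraph $\mathcal H(C)$ whose vertices are the towers in $C$, with one edge for each edge of $\Gamma$ joining two different towers in $C$. A {\em skeleton} of $(D,E,\Gamma)$ is a graph $\Phi\subset\Gamma\cap E$ whose edges in each class $C$ consist of a spanning tree of every component of $\mathcal H(C)$.
\end{definition}

\begin{lemma}\label{skeleton}
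Every triple $(D,E,\Gamma)$ has a skeleton $\Phi$. The endpoints of any edge of $\Gamma\cap E$ are joined by a path in $D\cup\Phi$, and
\[
\|\Phi\|\leq2\int_A|[x]_D|^{-1}\,d\mu(x).
\]
\end{lemma}

\begin{proof}
Choose the trees measurably in each class. The endpoints of an edge of $\Gamma\cap E$ lie in towers from one component of the associated graph, and these towers are joined in its spanning tree. A class $C$ contains $\sum_{x\in C}|[x]_D|^{-1}$ towers, and the sum of the $\Phi$-degrees of its points is at most twice this number. Now integrate, using (\ref{transport}).
\end{proof}

\begin{example}
Suppose that $\Gamma$ joins each point $x$ to $T^{\pm1}x$, where $T$ is an aperiodic transformation, such as the Vershik map of an ordered Bratteli diagram. Suppose also that the classes of $E$ are segments of $T$-orbits. Running through a class $C$ in order traces an Eulerian path in $\mathcal H(C)$, which may enter a tower many times. For each tower other than the final one, keep only the maximal edge that leaves it. These edges form a skeleton: it is the tree of last exits of \cite{AB}. This is the counterpart of the choice of extremal edges in \cite{BKY}.
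\end{example}

\subsection{Completing a link}\label{completing}

\begin{proposition}\label{completion}
If a stable orbit equivalence has a link, then its restriction to some set of positive measure has a complete link.
\end{proposition}

\begin{proof}
Let $\Gamma^0$ be a link. Restricting to the union of its infinite components, we may assume that every point of $W$ has an infinite component. Let $R^0$ be the equivalence relation on $W$ whose classes are these components. Write $R_W$ as an increasing union of finite equivalence relations $E_n$, and put $D_n=E_n\cap R^0$. Since $D_n$ increases to $R^0$, we have $\int_W|[x]_{D_n}|^{-1}d\mu\to0$.

For each pair $(g,t)\in G\times H$, consider the graph that joins $x$ to $gx$ whenever both lie in $W$ and $gx=tx$. Enumerate these graphs as $\Delta^1,\Delta^2,\dots$. Their union is $R_W$, and each has finite entropy for both actions by Lemma \ref{basic}(3).

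Fix $i$, let $\Phi_n$ be a skeleton of $(D_n,E_n,\Delta^i)$, and put
\[
\Psi_n=\Phi_n\cup(\Delta^i\setminus E_n).
\]
Two points of one tower are joined by a path in $\Gamma^0$. Hence, by Lemma \ref{skeleton}, the endpoints of every edge of $\Delta^i$ are joined by a path in $\Gamma^0\cup\Psi_n$. The same lemma gives $\|\Phi_n\|\to0$, and $\|\Delta^i\setminus E_n\|\to0$ because $\|\Delta^i\|$ is finite. The sizes computed with $\mu$ and with $\nu$ are proportional. So by Lemma \ref{basic}(2) there is $n$ such that $\Gamma^i:=\Psi_n$ has entropy at most $2^{-i}$ for both actions.

The graph $\bigcup_{i\geq0}\Gamma^i$ is a complete link.
\end{proof}

\subsection{Entropy along connected classes}\label{connected}

In this subsection only the action $\alpha$ is involved. {\em We fix a graph $\Gamma$ with $I_\alpha(\Gamma)<\infty$, and finite equivalence relations $E_n$ increasing to $R_\alpha$ such that every class of $E_n$ is connected in $\Gamma\cap E_n$.}

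For every finite set $K\subset G$ we have
\begin{equation}\label{invariance}
\mu\{x:Kx\not\subset[x]_{E_n}\}\longrightarrow0.
\end{equation}
We first show that the classes can be reconnected by graphs whose stars are almost constant.

\begin{proposition}\label{shapes}
Let $\eps>0$. For all large $n$ there is a graph $\Lambda_n$ whose components are the classes of $E_n$, and such that $\Ent_\mu(S_{\Lambda_n})<2\eps$.
\end{proposition}

\begin{proof}
Take $\delta$ from Lemma \ref{basic}(2). Since $G$ is infinite, it has a finite symmetric subset $K$ with $2/|K|<\delta$. Let $\delta_n$ be the measure in (\ref{invariance}), put
\[
\Lambda_n'=\{(x,kx):x\in X,\ k\in K\}\cap E_n,
\]
and let the towers be the components of $\Lambda'_n$. They define an equivalence relation $D_n\subset E_n$. Let $\Phi_n$ be a skeleton of $(D_n,E_n,\Gamma)$, and put $\Lambda_n=\Lambda_n'\cup\Phi_n$. Since the classes of $E_n$ are connected in $\Gamma\cap E_n$, Lemma \ref{skeleton} shows that they are the components of $\Lambda_n$.

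If $Kx\subset[x]_{E_n}$, then the tower of $x$ has at least $|K|$ points. Therefore $\|\Phi_n\|\leq2/|K|+2\delta_n$. This is less than $\delta$ for large $n$, and then $I_\alpha(\Phi_n)<\eps$. The star of $\Lambda_n'$ is determined by the $|K|$ sets $\{x:kx\notin[x]_{E_n}\}$, each of which has measure at most $\delta_n$. Thus
\[
\Ent_\mu(S_{\Lambda_n})\leq|K|\,\eta(\delta_n)+I_\alpha(\Phi_n)<2\eps
\]
for all large $n$.
\end{proof}

\begin{definition}
Let $P$ be a labeling and let $B_n$ be a transversal of $E_n$. The {\em shape} of $b\in B_n$ is the finite set $\Sigma_n(b)=\{a\in G:ab\in[b]_{E_n}\}$. The {\em pattern labeling} $f_n$ is defined by
\[
f_n(b)=\bigl(\Sigma_n(b),\,(P(ab))_{a\in\Sigma_n(b)}\bigr)\ \text{ for } b\in B_n,\qquad f_n=*\ \text{ outside }B_n .
\]
\end{definition}

Writing the name of a tower on its base is a classical device, which goes back to Rokhlin's construction of generators. The point of the next theorem is that the shapes are not chosen by us, and they are part of the information to be stored.

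\begin{theorem}\label{patterns}
If $\Ent_\mu(P)<\infty$, then for any choice of transversals
\[
\limsup_{n\to\infty}\Ent_\mu(f_n)\leq h(\alpha,P).
\]
\end{theorem}

\begin{proof}
Fix $\eps>0$ and a finite set $F\subset G$ containing $e$. Let $n$ be large enough for Proposition \ref{shapes}. We assign weights first to the shapes and then to the names written on them.

\medskip
{\em Claim 1.} There is a function $q_1\geq0$ on the finite subsets of $G$, with sum at most $1$, such that
\[
\int_{B_n}-\log q_1(\Sigma_n(b))\,d\mu(b)<2\eps .
\]

Write $S=S_{\Lambda_n}$ and let $p$ be the law of $S$. Fix an enumeration of $G$, and consider the following procedure, which reads finite subsets $s_1,s_2,\dots$ of $G$ one at a time. Put $a_1=e$. After reading $s_j$, let $a_{j+1}$ be the first element of
\[
(s_1a_1\cup\dots\cup s_ja_j)\setminus\{a_1,\dots,a_j\}.
\]
If this set is empty, stop and output $\{a_1,\dots,a_j\}$. Let $q_1(\Sigma)$ be the probability that the output is $\Sigma$ when the $s_j$ are independent with law $p$. Clearly $\sum_\Sigma q_1(\Sigma)\leq1$.

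Given $b\in B_n$, run the procedure with $s_j=S(a_jb)$. The neighbours of $a_jb$ in $\Lambda_n$ are the points of $s_ja_jb$, and the component of $b$ is $[b]_{E_n}$. As the action is free, the procedure lists $\Sigma_n(b)$ without repetition and stops. Hence
\[
q_1(\Sigma_n(b))\geq\prod_{x\in[b]_{E_n}}p(S(x)).
\]
By (\ref{transport}), the integral in the claim is at most $\Ent_\mu(S)<2\eps$.

\medskip
Let $p_1$ and $p_F$ be the laws of $P$ and $P^F$, and put
\[
U_n=\{x:FF^{-1}x\not\subset[x]_{E_n}\},\qquad \gamma_n=\int_{U_n}-\log p_1(P(x))\,d\mu(x).
\]

{\em Claim 2.} There is a function $q_2(\Sigma,w)\geq0$ with $\sum_wq_2(\Sigma,w)\leq1$ for every shape $\Sigma$, such that
\[
\int_{B_n}-\log q_2(f_n(b))\,d\mu(b)\leq\frac{\Ent_\mu(P^F)}{|F|}+\gamma_n .
\]

Put $\Sigma^\circ=\{a\in\Sigma:Fa\subset\Sigma\}$. For $s\in\Sigma$, let $u(s)$ be the proportion of elements $f\in F$ such that $f^{-1}s\notin\Sigma^\circ$. Give weight $1/|F|$ to the set $Fa$ for each $a\in\Sigma^\circ$, and weight $u(s)$ to the singleton $\{s\}$. Every point of $\Sigma$ is then covered with total weight $1$. By (\ref{finner}), the function
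\[
q_2(\Sigma,w)=\prod_{a\in\Sigma^\circ}p_F\bigl((w_{fa})_{f\in F}\bigr)^{1/|F|}\prod_{s:\,u(s)>0}p_1(w_s)^{u(s)}
\]
has sum at most $1$ over $w$. If $\Sigma=\Sigma_n(b)$ and $sb\notin U_n$, then $u(s)=0$. So
\[
-\log q_2(f_n(b))\leq\sum_{x\in[b]_{E_n}}\Bigl(-\frac{\log p_F(P^F(x))}{|F|}-1_{U_n}(x)\log p_1(P(x))\Bigr),
\]
and the claim follows from (\ref{transport}).

\medskip
Now apply (\ref{gibbs}) with $q(\Sigma,w)=q_1(\Sigma)q_2(\Sigma,w)$. We obtain
\[
\Ent_\mu(f_n)\leq\eta(\mu(B_n))+2\eps+\frac{\Ent_\mu(P^F)}{|F|}+\gamma_n .
\]
Here $\mu(B_n)\to0$, because the orbits are infinite. Also $\gamma_n\to0$, because $\mu(U_n)\to0$ by (\ref{invariance}) and $P$ has finite entropy. Since $\eps$ and $F$ were arbitrary, the theorem follows.
\end{proof}

\section{Orbit equivalences that preserve entropy}\label{preservation}

Along a complete link, a pattern written in the coordinates of $G$ can be rewritten in the coordinates of $H$. Together with the results of Section \ref{skeletons}, this gives our criterion. Infinite entropy is allowed.

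\begin{theorem}\label{criterion}
Let $\alpha$ and $\beta$ be ergodic, and suppose that a stable orbit equivalence between them, defined on $W$, has a link. Then
\[
\frac{h(\alpha)}{\mu(W)}=\frac{h(\beta)}{\nu(W)} .
\]
\end{theorem}

\begin{proof}
On $W$ we have $\nu=c\mu$, where $c=\nu(W)/\mu(W)$. This constant does not change when $W$ is replaced by a subset. So by Proposition \ref{completion} we may assume that there is a complete link $\Gamma$. The hypotheses are symmetric in the two actions, and therefore it suffices to prove that $h(\beta,Q)\leq c\,h(\alpha)$ for every finite labeling $Q$ of $Y$.

\medskip
{\em Step 1: moving $Q$ to $W$.} Apply Lemma \ref{retract} to $\beta$, obtaining a partition $(Y_i)$ of $Y$ and elements $t_i\in H$. Put $Q_i(y)=Q(t_i^{-1}y)$ for $y\in t_iY_i$, and $Q_i(y)=*$ otherwise. If $Q$ takes $N$ values, then
\[
\Ent_\nu(Q_i)\leq\eta(\nu(Y_i))+\nu(Y_i)\log N .
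\]
These bounds are summable, and at almost every point only finitely many $Q_i$ differ from $*$. Thus $Q'=(Q_i)_{i\geq0}$ is a labeling of finite entropy, and it is constant outside $W$. For each $y$ there is exactly one $i$ with $Q_i(t_iy)\neq*$, and this value is $Q(y)$. So $Q$ is measurable with respect to the $H$-translates of $Q'$.

\medskip
{\em Step 2: a labeling of $X$.} For $x\in W$ let
\[
J(x)=\{(g,t)\in G\times H:(x,gx)\in\Gamma,\ gx=tx\}.
\]
The numbers $m(g,t)=\mu\{x\in W:(g,t)\in J(x)\}$ form a finite measure on $G\times H$. Its two marginals have finite entropy, because $I_\alpha(\Gamma)$ and $I_\beta(\Gamma)$ are finite. By subadditivity of entropy, $\sum_{g,t}\eta(m(g,t))<\infty$, and so $J$ has finite entropy. Define $P=(Q',J)$ on $W$, and $P=*$ on $X\setminus W$. Then $\Ent_\mu(P)<\infty$.

\medskip
{\em Step 3: connected classes.} Apply Lemma \ref{retract} to $\alpha$. Let $\widehat\Gamma$ be obtained from $\Gamma$ by joining each $x\in X_i$, $i\geq1$, to $g_ix$. Then
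\[
I_\alpha(\widehat\Gamma)\leq I_\alpha(\Gamma)+2\sum_{i\geq 1}\eta(\mu(X_i))<\infty,
\]
and the components of $\widehat\Gamma$ are the orbits of $\alpha$. Take finite equivalence relations $E_n'$ increasing to $R_\alpha$, and let the classes of $E_n$ be the components of $\widehat\Gamma\cap E_n'$. Every finite path in $\widehat\Gamma$ lies in one class of $E_n'$ for large $n$, so $E_n$ also increases to $R_\alpha$.

Choose a transversal $B_n$ of $E_n$, taking a point of $W$ from every class that meets $W$. Let $f_n$ be the pattern labeling of $P$. By Theorem \ref{patterns}, applied to $\widehat\Gamma$, and by (E1),
\begin{equation}\label{upper}
\limsup_{n\to\infty}\Ent_\mu(f_n)\leq h(\alpha).
\end{equation}

{\em Step 4: changing coordinates.} We claim that, for $b\in B_n\cap W$, the value $f_n(b)$ determines the set
\[
\Pi_n(b)=\{(t,Q'(tb)):t\in H,\ tb\in[b]_{E_n}\cap W\}.
\]
The pattern shows which $a\in\Sigma_n(b)$ satisfy $ab\in W$, and it gives $Q'(ab)$ and $J(ab)$ for these $a$. It remains to find the element $\tau(a)\in H$ such that $ab=\tau(a)b$. We have $\tau(e)=e$, and
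\[
\tau(ga)=t\,\tau(a)\quad\text{whenever }(g,t)\in J(ab)\text{ and }ga\in\Sigma_n(b).
\]
A point outside $W$ has only one neighbour in $\widehat\Gamma$. Hence $[b]_{E_n}\cap W$ is connected in $\Gamma\cap E_n$, and these rules determine $\tau$. The claim is proved.

Define a labeling $f_n'$ of $Y$ by $f_n'=f_n$ on $B_n\cap W$, and $f_n'=*$ elsewhere. A point $y$ lies in $W$ and has $Q'(y)=v$ if and only if, for some $t\in H$, the point $b=t^{-1}y$ lies in $B_n\cap W$ and $(t,v)\in\Pi_n(b)$. By the claim, this condition on $t$ depends only on $f_n'(t^{-1}y)$. So $Q'$, and with it $Q$, is measurable with respect to the $H$-translates of $f_n'$. By (E2),
\[
h(\beta,Q)\leq\Ent_\nu(f_n').
\]
The level sets of $f_n'$, other than that of $*$, are level sets of $f_n$, and on them $\nu=c\mu$. The symbol $*$ contributes at most $\nu(B_n\cap W)$ to the entropy. Therefore
\[
\Ent_\nu(f_n')\leq c\,\Ent_\mu(f_n)+c\,(1+|\log c|)\,\mu(B_n).
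\]
Letting $n\to\infty$ and using (\ref{upper}), we get $h(\beta,Q)\leq c\,h(\alpha)$.
\end{proof}

\begin{theorem}\label{main}
Let $\alpha$ and $\beta$ be orbit equivalent free measure preserving actions of countably infinite amenable groups $G$ and $H$. Suppose that there is a finite set $K\subset G$, generating an infinite subgroup, such that $\kappa(k,\cdot)$ has finite Shannon entropy for every $k\in K$. Then $h(\alpha)=h(\beta)$.

In particular, Shannon orbit equivalence preserves entropy whenever at least one of $G$ and $H$ is not locally finite.
\end{theorem}

\begin{proof}
The two actions have the same invariant sets, and hence the same ergodic components. By concavity of entropy, each $\kappa(k,\cdot)$ has finite entropy on almost every component. By (E3) we may thus assume that the actions are ergodic. Let $\Gamma$ join $x$ to $kx$ for all $x\in X$ and $k\in K$. Its components are the orbits of the subgroup generated by $K$, so they are infinite. Also
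\[
I_\alpha(\Gamma)\leq2|K|,\qquad I_\beta(\Gamma)\leq2\sum_{k\in K}\bigl(1+\Ent_\mu(\kappa(k,\cdot))\bigr).
\]
Thus $\Gamma$ is a link, and Theorem \ref{criterion} applies with $W=X=Y$.

A group that is not locally finite has an infinite finitely generated subgroup. Exchanging the two actions if necessary, we obtain the last statement.
\end{proof}

For instance, one element of infinite order in $G$ whose cocycle has finite entropy forces the entropies to agree. Theorem \ref{criterion} also says something about every orbit equivalence that changes entropy.

\begin{corollary}
Suppose that $\alpha$ and $\beta$ are ergodic, have the same orbits, and have different entropies. Then for all finite symmetric sets $K\subset G$ and $L\subset H$, the graph $\{(x,y):y\in Kx\cap Lx\}$ has only finite components.
\end{corollary}

\begin{proof}
By Lemma \ref{basic}(3), it would otherwise be a link.
\end{proof}

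\begin{example}
Let $T$ be an aperiodic ergodic transformation, and let $T_W$ be the transformation induced on $W$. The identity of $W$ is a stable orbit equivalence between them. The return time to $W$ is integrable, so it has finite entropy. Hence the graph joining $x$ to $T_W^{\pm1}x$ is a link, and Theorem \ref{criterion} becomes Abramov's formula $h(T_W)=h(T)/\mu(W)$.
\end{example}

Next we show that dropping the hypothesis on the second cocycle enlarges the family of pairs of groups that can be compared. Bowen proved that integrable orbit equivalence preserves the growth of finitely generated groups (see the appendix of \cite{Au2}). This is false for Shannon orbit equivalence \cite{KL24}, but a weak form of it remains true.

\begin{proposition}\label{growth}
Let $G$ be finitely generated and $H=\Z^d$. If $\alpha$ and $\beta$ are orbit equivalent and every $\kappa(g,\cdot)$ has finite entropy, then $G$ has subexponential growth.
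\end{proposition}

\begin{proof}
Let $K$ be a finite symmetric generating set containing $e$, and fix $r\geq 1$. For $k\in K$ put $v_k(x)=\kappa(k,x)$ if $\|\kappa(k,x)\|_\infty>r$, and $v_k(x)=0$ otherwise. Let $p$ be the average of the laws of the $v_k$, and let $\eps_r$ be its entropy. Then $\eps_r\to0$ as $r\to\infty$, and $\int-\log p(v_k)\,d\mu\leq|K|\eps_r$ for each $k$.

Let $q$ be the convolution of $p^{*n}$ with the uniform law on $\{-rn,\dots,rn\}^d$. If $g=k_n\cdots k_1\in K^n$, then the cocycle identity gives
\[
q(\kappa(g,x))\geq(2rn+1)^{-d}\prod_{i=1}^np\bigl(v_{k_i}(k_{i-1}\cdots k_1x)\bigr).
\]
The map $g\mapsto\kappa(g,x)$ is injective. So by Jensen's inequality, the average of $-\log q(\kappa(g,x))$ over $g\in K^n$ is at least $\log|K^n|$. Integrating, we find that
\[
\log|K^n|\leq n|K|\eps_r+d\log(2rn+1).
\]
Divide by $n$, let $n\to\infty$, and then let $r\to\infty$.
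\end{proof}

\begin{remark}\label{lamplighter}
It follows that no free action of the lamplighter group $(\Z/2\Z)\wr\Z$ is Shannon orbit equivalent to an action of $\Z$. On the other hand, the F{\o}lner tilings of \cite[Section 6]{DKLT} give an orbit equivalence between actions of these two groups for which the cocycle of $\Z$ is integrable. That cocycle is Shannon by \cite[Lemma 2.1]{Au}, so Theorem \ref{main} applies to such orbit equivalences.
\end{remark}

\section{Orderings on the orbits of locally finite groups}\label{locfin}

In this section we treat the pairs of groups that Theorem \ref{main} leaves out. We use two known results. The first is a theorem of Sekanina \cite{Se}: the vertices of a finite connected graph can be ordered so that consecutive vertices are at distance at most $3$. The second is Vershik's lacunary isomorphism theorem \cite{V68,V95}.

\medskip
{\em Let $(E_n)$ and $(E_n')$ be increasing sequences of finite measure preserving equivalence relations on nonatomic standard probability spaces, each with an ergodic union. Suppose that, for every $n$, all classes of $E_n$ and $E'_n$ have the same cardinality. Then there are a subsequence $(n_i)$ and a measure isomorphism that carries $E_{n_i}$ onto $E'_{n_i}$ for every $i$.}
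\medskip

When $G=H$, this theorem can be applied to the orbits of finite subgroups, and it gives a bounded orbit equivalence. For two different groups the orders of the finite subgroups may be coprime. We therefore group their orbits into classes of more divisible cardinalities, at a finite cost in entropy. Below, a finite equivalence relation is regarded as a graph.

\begin{proposition}\label{grouping}
Let $G$ be locally finite. There is an increasing sequence of finite equivalence relations $E_n\subset R_\alpha$ on $X$ such that
\begin{enumerate}
\item all classes of $E_n$ have the same cardinality $r_n$, and $n!$ divides $r_n$;
\item for every $g\in G$ there is $n$ such that $(x,gx)\in E_n$ for almost every $x$;
\item $I_\alpha(E_n)<\infty$ for every $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enumerate $G$ and put $G_0=\{e\}$. Given a finite subgroup $G_n$ of order $q_n$, adjoin to it $q_n$ elements in succession, each time taking the first element outside the subgroup generated so far. Let $G_{n+1}$ be the resulting subgroup, and let $A_n$ consist of these elements, their inverses and $e$. Each new element at least doubles the order, so
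\[
G=\bigcup_nG_n,\qquad q_{n+1}\geq2^{q_n}q_n,\qquad|A_n|\leq3q_n .
\]

Call the $G_n$-orbits {\em $n$-towers}. To each $(n+1)$-tower we associate the graph whose vertices are the $n$-towers in it, two of them being adjacent if an element of $A_n$ moves a point of one into the other. This graph is connected. Order its vertices by Sekanina's theorem, and cut the ordered list into consecutive {\em $n$-blocks} of $n!$ towers each. There remain $\ell_n<n!$ towers at the end of the list, which we call {\em spare}. The number $\ell_n$ depends only on $n$. Two points of one of these blocks differ by an element of the set
\[
L_n=(G_nA_n)^{3\cdot n!},\qquad\text{where}\quad\log|L_n|\leq3\cdot n!\,\log(3q_n^2).
\]
The union of the spare $n$-towers has measure at most $\eps_n=n!\,q_n/q_{n+1}$, and $\eps_n\to0$.

It remains to put the spare towers into blocks. Define the {\em depth} of an $n$-tower as the least $j\geq0$ such that the $(n+j)$-tower containing it is not spare. The depth is finite almost everywhere. We partition the $n$-towers of depth $j$ into $n$-blocks of $n!$ towers, by induction on $j$ and simultaneously for all $n$. For $j=0$ this has been done. The $n$-towers of depth $j+1$ are the spare $n$-towers inside $(n+1)$-towers of depth $j$. Each $(n+1)$-block of depth $j$ contains $(n+1)!\,\ell_n$ of them. This number is divisible by $n!$, so we can divide them measurably into $n$-blocks inside that $(n+1)$-block.

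Let the classes of $E_n$ be the $n$-blocks, viewed as subsets of $X$. By construction $E_n\subset E_{n+1}$. Statement (1) holds with $r_n=n!\,q_n$, and (2) holds because every $G_n$-orbit lies in a class of $E_n$.

To prove (3), fix $n$. For $m\geq n$, let $E_n^{(m)}$ be the part of $E_n$ formed by the blocks of depth $m-n$. Such a block lies in an $m$-block of depth $0$, so the graph $E_n^{(m)}$ uses only elements of $L_m$. In particular its entropy is finite. If $m>n$, then all its vertices lie in spare $(m-1)$-towers, and so $\|E_n^{(m)}\|\leq r_n\eps_{m-1}$. For large $m$ we have $m!\leq q_{m-1}\leq\log_2q_m$, and Lemma \ref{basic}(3) gives
\[
I_\alpha(E_n^{(m)})\leq\eta(r_n\eps_{m-1})+r_n\eps_{m-1}\log|L_m|=O\Bigl(\frac{(\log q_m)^4}{q_m}\Bigr).
\]
These bounds are summable over $m$, which proves (3).
\end{proof}

\begin{theorem}\label{trivial}
If $G$ and $H$ are countably infinite locally finite groups, then every free ergodic action of $G$ is Shannon orbit equivalent to every free ergodic action of $H$.
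\end{theorem}

\begin{proof}
Let $(E_n)$ and $(E_n')$ be the sequences that Proposition \ref{grouping} gives for $\alpha$ and $\beta$, with class cardinalities $r_n$ and $r_n'$. By statement (1) there are increasing sequences $(a_i)$ and $(b_i)$ such that each term of
\[
r_{a_1},\ r'_{b_1},\ r_{a_2},\ r'_{b_2},\ \dots
\]
properly divides the next. By grouping classes, insert between $E_{a_i}$ and $E_{a_{i+1}}$ an equivalence relation with classes of cardinality $r'_{b_i}$. Likewise, insert between $E'_{b_i}$ and $E'_{b_{i+1}}$ one with classes of cardinality $r_{a_{i+1}}$. After discarding $E_{a_1}$, we have two increasing sequences with the same cardinalities, whose unions are $R_\alpha$ and $R_\beta$. By monotonicity, all their terms have finite entropy for the corresponding action.

Vershik's theorem gives a measure isomorphism that identifies the two sequences along a subsequence. It is therefore an orbit equivalence. Let $g\in G$. By statement (2), almost all pairs $(x,gx)$ lie in one of the identified relations, say $E$. Hence
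\[
\Ent_\mu(\kappa(g,\cdot))\leq\sum_{t\in H}\eta\bigl(\mu\{x:gx=tx\}\bigr)\leq I_\beta(E)<\infty .
\]
The same argument applies to $\lambda$.
\end{proof}

Every countably infinite amenable group has free ergodic actions of different entropies, namely its nontrivial Bernoulli actions. So Theorems \ref{main} and \ref{trivial} give the following characterization.

\begin{corollary}\label{dichotomy}
For countably infinite amenable groups $G$ and $H$, the following statements are equivalent:
\begin{enumerate}
\item any two Shannon orbit equivalent free measure preserving actions of $G$ and $H$ have the same entropy;
\item at least one of $G$ and $H$ is not locally finite.
\end{enumerate}
\end{corollary}

Theorem \ref{criterion} remains valid for locally finite groups. Our last example shows that it yields a growth condition of the kind found by Vershik (see \cite{V95}).

\begin{example}
Let $G$ be the union of a strictly increasing sequence of finite subgroups $G_n$, with $G_0=\{e\}$. Suppose that two free ergodic actions of $G$ on $X$ have the same $G_n$-orbits for every $n$, and that
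\[
\sum_n\frac{\log|G_{n+1}|}{|G_n|}<\infty .
\]
Let $E_n$ be the common orbit relation of $G_n$, and let $\Phi_n$ be a skeleton of $(E_n,E_{n+1},E_{n+1})$. Then $\|\Phi_n\|\leq2/|G_n|$, and for either action $\Phi_n$ uses only elements of $G_{n+1}$. By Lemma \ref{basic}(3), the graph $\bigcup_n\Phi_n$ is a complete link. Hence the two actions have the same entropy.
\end{example}

\end{document}
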